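\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\surp}{surp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}

\title{MaxCut versus clique number, up to the exponent $5/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jin, Milojevi\'c and Tomon proved that a graph with $m$ edges and no clique of size $m^{1/2-\delta}$ has a cut of size $m/2+m^{1/2+\eps}$ for some $\eps=\eps(\delta)>0$. We show that every $\eps<\min\{\delta/2,1/8\}$ works. This is optimal for all $\delta\le 1/4$.

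We also show that every $K_r$-free graph has a cut of size $m/2+m^{5/8+\Omega(1/r)-o(1)}$. The best previous exponent valid for all $r$ was $0.614$ (or $0.616$ after numerical optimisation), due to Yip. Both results come from a new way of finding cliques in graphs whose smallest eigenvalue is small in absolute value, based on an entropy argument.
\end{abstract}

\section{Introduction}

The \emph{MaxCut} $\mathrm{mc}(G)$ of a graph $G$ is the largest number of edges crossing a partition of its vertices into two parts. If $G$ has $m$ edges, then a random partition shows that $\mathrm{mc}(G)\ge m/2$, so the quantity of interest is the \emph{surplus} $\surp(G)=\mathrm{mc}(G)-m/2$. Edwards \cite{Edw} proved that $\surp(G)=\Omega(m^{1/2})$, and complete graphs attain this order of magnitude. We study how the bound grows once large complete subgraphs are forbidden.

\subsection{MaxCut in graphs without large cliques}

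Alon \cite{Alon} showed that the least surplus of a triangle-free graph is $\Theta(m^{4/5})$. For $K_r$-free graphs, Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS} conjectured a lower bound of the form $m^{3/4+\eps_r}$, and Glock, Janzer and Sudakov \cite{GJS} obtained the exponent $\frac12+\frac{3}{4r-2}$. The first exponent that stays away from $1/2$ as $r\to\infty$ is due to Zhang \cite{Zhang}. It was raised to $0.51$ by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}, to $0.55-o(1)$ by Janzer, Tomon and Yip \cite{JTY}, and to $0.614-o(1)$ by Yip \cite{Yip}. Yip notes that numerical optimisation gives $0.616$, and that his method meets an obstacle at $5/8$.

Jin, Milojevi\'c and Tomon \cite{JMT} found that a far weaker hypothesis already gives a polynomial gain: if $G$ has no clique of size $m^{1/2-\delta}$, then $\surp(G)\ge m^{1/2+\eps}$ for some $\eps=\eps(\delta)>0$. Their proof gives $\eps=\delta/30$ for very small $\delta$, and the proof in \cite{JMTZ} gives a value $\eps\le\delta/4$. (For small $\delta$ and $n$-vertex graphs of density $n^{-o(1)}$, the relation $\eps\approx\delta/2$ can be read off from \cite[Theorem 10.3]{JMTZ}.) Our main result is the following.

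\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every graph $G$ with $m\ge2$ edges and clique number $\omega$ satisfies
\[
\surp(G)\ge \frac{c}{(\log m)^{19}}\cdot\min\left\{m^{5/8},\ \frac{m^{3/4}}{\sqrt{\omega}}\right\}.
\]
\end{theorem}

Random graphs show that this is sharp, apart from the power of the logarithm, in the whole range $m^{1/4}\le\omega\le m^{1/2}$; see Lemma \ref{lem:random}. In particular, we obtain the optimal exponent in the theorem of \cite{JMT} for every $\delta\le1/4$.

\begin{corollary}\label{cor:delta}
Let $0<\delta<1/2$. If $\eps<\min\{\delta/2,1/8\}$ and $m$ is sufficiently large, then every graph with $m$ edges and no clique of size $m^{1/2-\delta}$ has a cut of size at least $m/2+m^{1/2+\eps}$. This fails for every $\eps>\delta/2$.
\end{corollary}

When the forbidden clique has fixed size, we can go past $5/8$.

\begin{theorem}\label{thm:Kr}
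For every $r\ge3$, every $K_r$-free graph $G$ with $m\ge2$ edges satisfies
\[
\surp(G)=\Omega_r\left(m^{\frac58+\frac{9}{8(8r-13)}}(\log m)^{-19}\right).
\]
\end{theorem}

This improves on the bounds of both \cite{GJS} and \cite{Yip} for every $r\ge6$. The conjecture of \cite{ABKS} remains open, and we do not know the optimal $\eps(\delta)$ for $\delta>1/4$.

\subsection{Smallest eigenvalue}

Let $\lambda_n$ be the smallest eigenvalue of the adjacency matrix of an $n$-vertex graph of average degree $d$. It is proved in \cite{JMTZ} that $|\lambda_n|\le d^{\gamma}$ forces a clique of size $d^{1-4\gamma}$ if $\gamma<1/10$ and $d$ is large. For dense graphs, the natural threshold is $\gamma=1/4$. Below it, the graph is close to a disjoint union of cliques \cite{JMTZ,Yip}, and a construction of de Caen \cite{Caen} shows that this fails at $1/4$. We reach the exponent $1/4$ in sparse graphs as well.

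\begin{theorem}\label{thm:eigen}
There is an absolute constant $C\ge1$ such that the following holds. Let $G$ be a graph on $n\ge3$ vertices with average degree $d$, and let $\lambda\ge\max\{2,|\lambda_n|\}$. Assume that $d\ge C\lambda^4(\log n)^{68}$.
\begin{itemize}
\item[(i)] $G$ contains a clique of size at least $d/(C\lambda^4)$.
\item[(ii)] If also $d^2\ge C\lambda^4n$, then $G$ contains a clique of size at least $d/(C\lambda^2)$.
\end{itemize}
\end{theorem}

Thus the range $\gamma<1/10$ extends to $\gamma<1/4$, at the cost of a constant factor, whenever $\log n=d^{o(1)}$. The result of \cite{JMTZ} needs no such condition on $n$.

Let us describe the method. As in \cite{Zhang,JMTZ,Yip}, we start from the fact that the adjacency matrix equals its entrywise square. The proofs in \cite{JMTZ,Yip} turn this into a recursion for the eigenvalues, and then pass repeatedly to neighbourhoods, losing many vertices each time. We use it instead to define a commutative multiplication on $\bC^n$, which is nearly associative when $\lambda^4\ll d$. An entropy argument shows that such a multiplication has an approximate idempotent. The idempotent points to a nearly complete subgraph on $\Omega(d/\lambda)$ vertices, with no density increment.

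Several earlier ideas lie behind this. The link between exact associativity and orthogonal decomposability of tensors appears in \cite{BDHR}. Conditioning until the entropy stops dropping is the principle of correlation rounding \cite{BRS} and of the de Finetti theorems of Brand\~ao and Harrow \cite{BH}. Our random process is a quantum trajectory, and the purification of such processes was studied by Maassen and K\"ummerer \cite{MK}. The work of Bateman and Katz \cite{BK} on additively nonsmoothing sets suggested that a structural statement should hold in Cayley graphs. In the commutative setting of Chowla's cosine problem, Shankar \cite{Sha} recently reached the exponent $1/4$ using a nearly idempotent Markov kernel.

After the preliminaries, we find approximate idempotents in Section \ref{sec:idem} and apply them to graphs in Section \ref{sec:dense}. Theorem \ref{thm:eigen} is proved in Section \ref{sec:cliques}, and the results on MaxCut in Section \ref{sec:cuts}.

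\section{Preliminaries}

Logarithms are natural, and implied constants are absolute unless a subscript says otherwise. We write $\|\cdot\|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|_{\op}$ for the operator norm, and $\|\cdot\|_1$ for the trace norm. The all-ones matrix is $J$, the entrywise product is $\circ$, and $M[B]$ is the principal submatrix of $M$ indexed by $B$. We write $M\succeq0$ if $M$ is positive semidefinite. By the Schur product theorem, this property is preserved under entrywise products.

If $G$ has adjacency matrix $A$, then
\begin{equation}\label{eq:surp}
\surp(G)=\frac14\max_{v\in\{-1,1\}^n}(-v^TAv)=\frac14\max_{v\in[-1,1]^n}(-v^TAv).
\end{equation}
In particular, passing to an induced subgraph does not increase the surplus. The next lemma reduces our problem to one about eigenvalues. This reduction is due to Janzer, Tomon and Yip \cite{JTY}; we prove it in the form we need.

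\begin{lemma}\label{lem:reduction}
Let $G$ have $n$ vertices and $m\ge1$ edges, and let $\ell=\lfloor\log_2n\rfloor+1$. If $s=\surp(G)\le m/(4\ell)$, then $G$ has an induced subgraph with $n'$ vertices, at least $m/(4\ell^2)$ edges, and smallest eigenvalue at least $-8s/n'$.
\end{lemma}

\begin{proof}
Consider an induced subgraph with $k$ vertices and adjacency matrix $A_0$. Put $\kappa=8s/k>0$, and let $v$ minimise $v^T(A_0+\kappa I)v$ over $[-1,1]^k$. The minimum is at most $0$, so \eqref{eq:surp} gives $\kappa\|v\|^2\le4s$, that is, $\|v\|^2\le k/2$. Hence $B=\{x:|v_x|<1\}$ has size at least $k/2$. The second-order condition for a minimum gives $A_0[B]+\kappa I\succeq0$, and $\kappa\le8s/|B|$.

Removing such sets one after another, we partition the vertices of $G$ into $\ell$ sets, some possibly empty, such that each nonempty part $B$ induces a graph with smallest eigenvalue at least $-8s/|B|$. Let $m_0$ be the number of edges inside the parts. Split the $\ell$ parts at random into groups of sizes $\lfloor\ell/2\rfloor$ and $\lceil\ell/2\rceil$. Two given parts are separated with probability at least $\frac12+\frac1{2\ell}$, so
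\[
\frac m2+s\ge(m-m_0)\Big(\frac12+\frac1{2\ell}\Big)\ge\frac m2+\frac m{2\ell}-m_0.
\]
Thus $m_0\ge m/(4\ell)$, and some part spans at least $m/(4\ell^2)$ edges.
\end{proof}

We identify $\bC^n\otimes\bC^n$ with the space of $n\times n$ matrices through $a\otimes b=ab^T$, so that $(P\otimes Q)X=PXQ^T$. The \emph{$i$-th marginal} of a tensor $Y\in(\bC^n)^{\otimes k}$ is $FF^*$, where $F$ is $Y$ written as an $n\times n^{k-1}$ matrix with rows indexed by the $i$-th factor. It does not change when an isometry is applied to another factor. As $\|PQ\|_1\le\|P\|\|Q\|$, the $i$-th marginals of two unit tensors $Y,Y'$ differ by at most $2\|Y-Y'\|$ in trace norm.

A \emph{state} is a positive semidefinite $n\times n$ complex matrix of trace $1$. Its \emph{entropy} is $S(\sigma)=-\tr(\sigma\log\sigma)\in[0,\log n]$. We use four standard results.

\begin{itemize}
\item The quantum Pinsker inequality (see \cite{Wat}) says that $\tr\sigma(\log\sigma-\log\tau)\ge\frac12\|\sigma-\tau\|_1^2$ for states $\sigma,\tau$. Hence a random state $\sigma$ with mean $\tau$ satisfies
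\begin{equation}\label{eq:pinsker}
\E S(\sigma)\le S(\tau)-\tfrac12\big(\E\|\sigma-\tau\|_1\big)^2.
\end{equation}
\item The Fannes--Audenaert inequality \cite{Aud} bounds $|S(\sigma)-S(\tau)|$ by $t\log n-t\log t-(1-t)\log(1-t)$, where $t=\frac12\|\sigma-\tau\|_1$. For $n\ge3$, this gives
\begin{equation}\label{eq:fannes}
|S(\sigma)-S(\tau)|\le3\sqrt t\,\log n.
\end{equation}
\item The Powers--St\o rmer inequality \cite{PS} says that $\|P^{1/2}-Q^{1/2}\|^2\le\|P-Q\|_1$ for $P,Q\succeq0$.
\item By the Takagi factorisation (see \cite{HJ}), every complex matrix $X=X^T$ can be written as $\sum_is_ia_ia_i^T$ with orthonormal $a_i\in\bC^n$ and $s_1\ge s_2\ge\dots\ge0$.
\end{itemize}

\section{Approximate idempotents}\label{sec:idem}

There are no graphs in this section. Let $V:\bC^n\to\bC^n\otimes\bC^n$ be a linear isometry such that $(Vh)^T=Vh$ for every $h$. One should think of $V^*(a\otimes b)$ as a commutative product of $a$ and $b$. Its failure to be associative is measured by
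\[
K=(V\otimes I)V-(I\otimes V)V:\ \bC^n\to(\bC^n)^{\otimes3}.
\]
Let $\Phi$ be the linear map on $n\times n$ matrices determined by $\Phi(hh^*)=(Vh)(Vh)^*$, where $Vh$ is viewed as a matrix. It maps states to states. Summing over the columns of an $n\times n$ matrix $X$, we see that
\begin{equation}\label{eq:marginal}
\text{the first marginal of }(V\otimes I)X\text{ is }\Phi(XX^*).
\end{equation}
Our goal in this section is the following lemma.

\begin{lemma}\label{lem:idem}
Let $n\ge3$ and $0<\eps\le1$. Let $\rho$ be a state with $\Phi(\rho)=\rho$ and $\tr(K\rho K^*)\le\eps$, and let $\Pi$ be an orthogonal projection with $\tr(\Pi\rho)\ge1/2$. Then there is a unit vector $h\in\bC^n$ such that
\[
\|\Pi h\|\ge\frac12\qquad\text{and}\qquad\|Vh-h\otimes h\|=O\big((\eps^{1/4}\log n)^{1/16}\big).
\]
\end{lemma}

We first show that if $Z$ is a complex symmetric Gaussian matrix and $ZZ^*$ is usually almost proportional to its mean, then two independent samples of $Z$ are usually almost proportional to each other. It is essential here that the Gaussians are complex. A \emph{standard complex Gaussian} has independent real and imaginary parts of mean $0$ and variance $1/2$.

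\begin{lemma}\label{lem:gauss}
Let $Z=\sum_ig_iB_i$, where $B_i=B_i^T$ are fixed complex matrices and the $g_i$ are independent standard complex Gaussians. Assume that $\E\|Z\|^2=1$, and put
\[
\tau=\E ZZ^*,\qquad\xi=\E\big\|ZZ^*-\|Z\|^2\tau\big\|_1.
\]
If $Z_1,Z_2$ are independent copies of $Z$, then $\E|\tr(Z_1Z_2^*)|^2\ge1-O(\xi^{1/4})$.
\end{lemma}

\begin{proof}
Note that $\xi\le2$. We estimate $\E\|Z_1Z_2^*\|_1$ from both sides. For $\zeta\in\{\pm1,\pm i\}$, the matrix $Y_\zeta=(Z_1+\zeta Z_2)/\sqrt2$ has the same distribution as $Z$. By polarisation,
\[
Z_1Z_2^*-\tr(Z_1Z_2^*)\tau=\frac12\sum_\zeta\zeta\big(Y_\zeta Y_\zeta^*-\|Y_\zeta\|^2\tau\big).
\]
Therefore
\begin{equation}\label{eq:upper}
\E\|Z_1Z_2^*\|_1\le\E|\tr(Z_1Z_2^*)|+2\xi.
\end{equation}

For the lower bound, write $|Z|=(Z^*Z)^{1/2}$ and $\mu=\E\|Z\|\le1$. Since $Z$ is symmetric, $Z^*Z$ is the entrywise conjugate of $ZZ^*$. The Powers--St\o rmer inequality thus gives $\E\big\||Z|-\|Z\|\bar\tau^{1/2}\big\|^2\le\xi$. As $\|\bar\tau^{1/2}\|=1$, it follows that $\big\|\E|Z|\big\|\ge\mu-\sqrt\xi$. By the polar decomposition, $\|Z_1Z_2^*\|_1=\big\||Z_1||Z_2|\big\|_1\ge\tr(|Z_1||Z_2|)$. Hence, by independence,
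\begin{equation}\label{eq:lower}
\E\|Z_1Z_2^*\|_1\ge\big\|\E|Z|\big\|^2\ge\mu^2-2\sqrt\xi.
\end{equation}

Put $R=\|Z_1\|\|Z_2\|$ and $D=R-|\tr(Z_1Z_2^*)|\in[0,R]$. Then $\E R=\mu^2$, so \eqref{eq:upper} and \eqref{eq:lower} give $\E D=O(\sqrt\xi)$. The variable $\|Z\|^2$ is a convex combination of exponential variables of mean $1$, so $\E\|Z\|^4\le2$ and $\E R^3=O(1)$. Finally, $\E R^2=1$, and so
\[
1-\E|\tr(Z_1Z_2^*)|^2\le2\,\E RD\le2(\E R^3)^{1/2}(\E D)^{1/2}=O(\xi^{1/4}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:idem}]
For a unit vector $h$, define the states
\[
\sigma(h)=\Phi(hh^*)=(Vh)(Vh)^*\qquad\text{and}\qquad\tau(h)=\Phi(\sigma(h)).
\]
They are the first marginals of $(I\otimes V)Vh$ and, by \eqref{eq:marginal}, of $(V\otimes I)Vh$. Thus
\begin{equation}\label{eq:close}
\|\sigma(h)-\tau(h)\|_1\le2\|Kh\|.
\end{equation}

We define a Markov chain on unit vectors. Given $h$, let $z=(Vh)g$, where $g\in\bC^n$ has independent standard complex Gaussian entries. Then $\E zz^*=\sigma(h)$ and $\E\|z\|^2=1$. The next vector $h'$ is $z/\|z\|$, with the law of $z$ weighted by $\|z\|^2$. In other words,
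\[
\E[F(h')\mid h]=\E_g\big[\|z\|^2F(z/\|z\|)\big]
\]
for all bounded measurable $F$. In particular,
\[
\E[h'h'^*\mid h]=\Phi(hh^*)\qquad\text{and}\qquad\E[\sigma(h')\mid h]=\tau(h).
\]
Choose $h_0$ from an orthonormal eigenbasis of $\rho$, with the eigenvalues as probabilities, and let $h_0,h_1,\dots$ be the resulting chain. Since $\Phi(\rho)=\rho$, we have $\E h_jh_j^*=\rho$ for all $j$. Consequently,
\begin{equation}\label{eq:stationary}
\E\|Kh_j\|^2\le\eps\qquad\text{and}\qquad\E\|\Pi h_j\|^2\ge1/2.
\end{equation}

\begin{claim}\label{claim:pure}
There is a unit vector $h$ with $\|\Pi h\|\ge1/2$, $\|Kh\|=O(\sqrt\eps)$ and $\tr\sigma(h)^2\ge1-O\big((\eps^{1/4}\log n)^{1/8}\big)$.
\end{claim}

\begin{proof}
Let $\xi(h)=\E\big[\|\sigma(h')-\tau(h)\|_1\mid h\big]$. By \eqref{eq:pinsker}, \eqref{eq:fannes} and \eqref{eq:close},
\[
\E[S(\sigma(h'))\mid h]\le S(\tau(h))-\tfrac12\xi(h)^2\le S(\sigma(h))+3\|Kh\|^{1/2}\log n-\tfrac12\xi(h)^2.
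\]
Apply this to $h_0,\dots,h_{k-1}$, take expectations and add. As entropy lies in $[0,\log n]$, we get from \eqref{eq:stationary} that
\[
\frac12\sum_{j<k}\E\,\xi(h_j)^2\le\log n+3k\eps^{1/4}\log n.
\]
Taking $k=\lceil\eps^{-1/4}\rceil$, we find $j$ with $\E\,\xi(h_j)^2\le8\eps^{1/4}\log n$. By \eqref{eq:stationary}, the event $\|\Pi h_j\|\ge1/2$ has probability at least $1/3$. Markov's inequality now shows that some value $h$ of $h_j$ satisfies
\[
\|\Pi h\|\ge1/2,\qquad\|Kh\|^2\le10\eps,\qquad\xi(h)^2\le80\eps^{1/4}\log n.
\]

Fix this $h$, and let $Z=Vz$ with $z=(Vh)g$ as above. This is a Gaussian matrix of the form considered in Lemma \ref{lem:gauss}. We have $\|Z\|=\|z\|$ and $\sigma(z/\|z\|)=ZZ^*/\|Z\|^2$, so the parameters $\tau$ and $\xi$ of that lemma equal $\tau(h)$ and $\xi(h)$. Since $V$ is an isometry, independent copies satisfy $\E|\tr(Z_1Z_2^*)|^2=\E|z_2^*z_1|^2=\tr\sigma(h)^2$. The claim follows from Lemma \ref{lem:gauss}.
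\end{proof}

Take $h$ from Claim \ref{claim:pure}, and put $\eta=(\eps^{1/4}\log n)^{1/16}\ge\sqrt\eps$. Let $Vh=\sum_is_ia_ia_i^T$ be a Takagi factorisation, and write $a=a_1$. Then $\sum_is_i^2=1$ and $\tr\sigma(h)^2=\sum_is_i^4\le s_1$. Hence
\begin{equation}\label{eq:rankone}
\|Vh-a\otimes a\|=\sqrt{2-2s_1}=O(\eta).
\end{equation}
Apply $V\otimes I$ and $I\otimes V$ to \eqref{eq:rankone}. As $\|Kh\|=O(\eta)$, we obtain $\|(Va)\otimes a-a\otimes(Va)\|=O(\eta)$. With $P=aa^*$, this implies $\|((I-P)\otimes I)Va\|=O(\eta)$. Since $Va$ is symmetric, also $\|(I\otimes(I-P))Va\|=O(\eta)$. So the unit tensor $Va$ is within $O(\eta)$ of $(P\otimes P)Va$, which is a multiple of $a\otimes a$. Thus $\|Va-\zeta a\otimes a\|=O(\eta)$ for some $\zeta\in\bC$ with $|\zeta|=1$.

Comparing with \eqref{eq:rankone} gives $\|a-\zeta h\|=\|Va-\zeta Vh\|=O(\eta)$, and therefore $\|Vh-\zeta^2h\otimes h\|=O(\eta)$. The vector $\zeta^2h$ has both required properties.
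\end{proof}

\section{Dense subgraphs from idempotents}\label{sec:dense}

In this section and the next, $G$ is a graph on $[n]$ with adjacency matrix $A$ and average degree $d$, where $n\ge3$, and $\lambda\ge\max\{2,|\lambda_n|\}$. Put
\[
M=A+\lambda I\succeq0\qquad\text{and}\qquad N=M\circ M=A+\lambda^2I.
\]
Let $u_1,\dots,u_n\in\bR^n$ be the columns of $M^{1/2}$. Then $\langle u_x,u_y\rangle=M_{xy}$ and $\langle u_x\otimes u_x,u_y\otimes u_y\rangle=N_{xy}$.

Say that $B\subset[n]$ is \emph{aligned} if there is $a\in\bR^n$ with $\|a\|\le1$ such that $\langle a,u_x\rangle\ge0.998$ for every $x\in B$. We will see in Section \ref{sec:cliques} that large aligned sets induce nearly complete graphs. Here we show that they exist.

\begin{lemma}\label{lem:aligned}
There is an absolute constant $C_0$ such that if $d\ge C_0\lambda^4(\log n)^{68}$, then $G$ has an aligned set of size at least $2^{-14}d/\lambda$.
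\end{lemma}

\begin{proof}
Throughout, $C_0$ is assumed to be sufficiently large. Let $U$ be the $n^2\times n$ matrix with columns $u_x\otimes u_x$. Then $U^TU=N$, which is positive definite. Hence
\[
V=UN^{-1/2}
\]
is a real isometry, and its range consists of symmetric matrices. Let $K$ and $\Phi$ be as in Section \ref{sec:idem}.

The matrices $M$ and $N$ commute, so $W=N^{1/2}M^{1/2}$ is symmetric and $M\preceq W\preceq N$. It follows that
\begin{equation}\label{eq:W}
\|W\|^2\ge\|M\|^2\ge dn\qquad\text{and}\qquad\|N-W\|\le\lambda^2\sqrt n.
\end{equation}
Let $\rho=W^2/\|W\|^2$. Put $\theta=d/(4\lambda)$, and let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $M$ with eigenvalue at least $\theta$.

\begin{claim}
We have $\Phi(\rho)=\rho$, $\tr(K\rho K^*)\le4\lambda^4/d$ and $\tr(\Pi\rho)\ge1/2$.
\end{claim}

\begin{proof}
Consider the tensors $T_k=\sum_xu_x^{\otimes k}$, which are invariant under all permutations of the factors. Written as an $n^2\times n$ matrix, $T_3$ is $UM^{1/2}=VW$. Written as an $n^2\times n^2$ matrix, $T_4$ is $UU^T=VNV^T$. That is,
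\[
T_3=(V\otimes I)W\qquad\text{and}\qquad T_4=(V\otimes V)N.
\]
The third marginal of $T_3$ is $W^2$, and by \eqref{eq:marginal} its first marginal is $\Phi(W^2)$. These are equal by symmetry, so $\Phi(\rho)=\rho$.

Applying $V$ to the third factor of $T_3$ gives $(V\otimes V)W$, which is within $\lambda^2\sqrt n$ of $T_4$ by \eqref{eq:W}. By the symmetry of $T_3$ and $T_4$, applying $V$ to the first or to the second factor of $T_3$ also gives a tensor within $\lambda^2\sqrt n$ of $T_4$. The difference of these two tensors, written as an $n^3\times n$ matrix, is $KW$. Therefore
\[
\tr(K\rho K^*)=\frac{\|KW\|^2}{\|W\|^2}\le\frac{4\lambda^4n}{dn}.
\]

Finally, let $\mu_1,\dots,\mu_n\ge0$ be the eigenvalues of $M$. Their sum is $\lambda n$, so
\[
\tr\big((I-\Pi)W^2\big)\le\sum_{\mu_i<\theta}\mu_i(\mu_i+\lambda^2)\le(\theta+\lambda^2)\lambda n\le\frac{dn}2\le\frac{\|W\|^2}2.\qedhere
\]
\end{proof}

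Let $\alpha=10^{-3}$ and $t=\lceil\alpha^{-1}\log n\rceil$. Apply Lemma \ref{lem:idem} with $\eps=4\lambda^4/d$. Since $(\eps^{1/4}\log n)^{1/16}=O(C_0^{-1/64}/\log n)$, we get a unit vector $h\in\bC^n$ with
\[
\|\Pi h\|\ge\frac12\qquad\text{and}\qquad\|Vh-h\otimes h\|\le\frac1{4t}.
\]
Let $f=M^{1/2}h$, so that $f(x)=u_x^Th$, and let $B=\{x:|f(x)|\ge1-\alpha\}$. The next claim says that $B$ is large. The reason is that high powers of an idempotent stay large, while high powers of $f$ are negligible outside $B$.

\begin{claim}
$|B|\ge\theta/32$.
\end{claim}

\begin{proof}
Define the linear map $L$ by $Ly=V^*(h\otimes y)$. Then $\|L\|_{\op}\le1$ and $\|Lh-h\|=\|V^*(h\otimes h-Vh)\|\le1/(4t)$. Hence $\|L^th-h\|\le1/4$. Setting $f_j=M^{1/2}L^jh$, we deduce that
\begin{equation}\label{eq:ft}
\|f_t\|^2\ge\theta\|\Pi L^th\|^2\ge\theta/16.
\end{equation}
For every $y\in\bC^n$, we have
\[
f\circ(M^{1/2}y)=U^T(h\otimes y)=N^{1/2}Ly.
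\]
As $\|N^{1/2}-M^{1/2}\|_{\op}\le\lambda$ and $\|L^{j+1}h\|\le1$, this shows that $\|f_{j+1}-f\circ f_j\|\le\lambda$.

Let $r_j$ be the norm of the restriction of $f_j$ to $[n]\setminus B$. Then $r_0\le\sqrt n$ and $r_{j+1}\le(1-\alpha)r_j+\lambda$, so $r_t\le1+\lambda/\alpha$. On the other hand,
\[
\sum_{x\in B}|f_t(x)|^2=\sum_{x\in B}|u_x^TL^th|^2\le\|M[B]\|_{\op}\le|B|+\lambda.
\]
Together with \eqref{eq:ft}, this gives $|B|\ge\theta/16-\lambda-(1+\lambda/\alpha)^2\ge\theta/32$, because $\theta\ge C_0\lambda^3/4$.
\end{proof}

By the pigeonhole principle, there are a $100$-th root of unity $\zeta$ and a set $B'\subset B$ of size at least $|B|/100$ such that $|\arg(\zeta f(x))|\le\pi/100$ for all $x\in B'$. The real vector $a=\mathrm{Re}(\zeta h)$ has norm at most $1$, and
\[
\langle a,u_x\rangle=\mathrm{Re}(\zeta f(x))\ge(1-\alpha)\cos(\pi/100)\ge0.998
\]
for all $x\in B'$. So $B'$ is aligned, and $|B'|\ge\theta/3200\ge2^{-14}d/\lambda$.
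\end{proof}

\section{From dense subgraphs to cliques}\label{sec:cliques}

Write $\overline G[B]$ for the complement of $G[B]$. The next lemma shows that $\overline G[B]$ has a large and very sparse induced subgraph whenever $B$ is large and aligned. The ideas in its proof are known: part (i) is a version of the triple Hadamard product argument of \cite{JMT}, and bounds like the one in (ii) appear in \cite{RST,JMT,JMTZ}.

\begin{lemma}\label{lem:clean}
Let $B$ be an aligned set.
\begin{itemize}
\item[(i)] If $|B|\ge100\lambda$, then there is $B_1\subset B$ with $|B_1|\ge|B|/2$ such that $\overline G[B_1]$ has average degree at most $3\lambda^3$.
\item[(ii)] If $|B|\ge400\lambda^4$, then $B$ contains a clique of size at least $|B|/(12\lambda^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We start with an observation about an arbitrary nonempty set $X$ of vertices. Let $\overline A$ be the adjacency matrix of $\overline G[X]$, let $\delta_x|X|$ be the degree of $x$ in this graph, and let $\delta$ be the average of the numbers $\delta_x$. Define
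\[
R=(\lambda-1)I-\overline A+(\delta_x+\delta_y)_{x,y\in X}.
\]
With $Q=I-J/|X|$, the identity $M[X]=J-\overline A+(\lambda-1)I$ gives
\[
R=QM[X]Q+\Big(\delta+\frac{\lambda-1}{|X|}\Big)J\succeq0.
\]

(i) As $B$ is aligned, $2e(G[B])+\lambda|B|=\|\sum_{x\in B}u_x\|^2\ge(0.998|B|)^2$. So the average degree of $\overline G[B]$ is at most $0.004|B|+\lambda\le|B|/50$. Let $B_1$ consist of the vertices of degree at most $|B|/25$ in $\overline G[B]$. Then $|B_1|\ge|B|/2$, and for $X=B_1$ we have $\delta_x\le1/10$ for all $x$.

By the Schur product theorem, $\sum_{x,y}R_{xy}^3\ge0$. The diagonal entries of $R$ are at most $\lambda$. There are $\delta|X|^2$ ordered pairs with $\overline A_{xy}=1$, and for these $R_{xy}\le-0.8$. The remaining pairs contribute at most $\sum_{x,y}(\delta_x+\delta_y)^3\le8|X|\sum_x\delta_x^3\le0.08\,\delta|X|^2$. Hence
\[
0\le\lambda^3|X|-(0.512-0.08)\delta|X|^2,
\]
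which gives $\delta|X|\le3\lambda^3$.

(ii) Now let $X$ consist of the vertices of degree at most $6\lambda^3$ in $\overline G[B_1]$. Then $|X|\ge|B|/4\ge100\lambda^4$, so the maximum degree $\Delta$ of $\overline G[X]$ is at most $|X|/(16\lambda)$. Take a vertex $v$ of degree $\Delta$ in $\overline G[X]$. Let $z\in\bR^X$ equal $\Delta/\lambda$ at $v$, equal $1$ on the neighbours of $v$ in $\overline G[X]$, and vanish elsewhere. Then
\[
0\le z^TRz\le\lambda\Big(\frac{\Delta^2}{\lambda^2}+\Delta\Big)-\frac{2\Delta^2}\lambda+\frac{2\Delta}{|X|}(2\Delta)^2\le\lambda\Delta-\frac{\Delta^2}{2\lambda}.
\]
Thus $\Delta\le2\lambda^2$, and a greedy choice gives a clique of size at least $|X|/(2\lambda^2+1)\ge|B|/(12\lambda^2)$.
\end{proof}

Lemmas \ref{lem:aligned} and \ref{lem:clean} already give the first part of Theorem \ref{thm:eigen}. For the second part, we enlarge the aligned set from size $\Omega(d/\lambda)$ to size $\Omega(d)$.

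\begin{proof}[Proof of Theorem \ref{thm:eigen}]
Let $C$ be sufficiently large. Replace $G$ by an induced subgraph of largest average degree. This does not decrease $d$ or increase $n$ or $|\lambda_n|$, so the hypotheses still hold. Moreover, every vertex now has degree at least $d/2$.

By Lemma \ref{lem:aligned} and Lemma \ref{lem:clean}(i), there is an aligned set $B$ of size $b\ge2^{-15}d/\lambda$ such that $\overline G[B]$ has average degree at most $3\lambda^3$. By Tur\'an's theorem, $B$ contains a clique of size at least $b/(3\lambda^3+1)\ge d/(C\lambda^4)$. This proves (i).

Assume now that $d^2\ge C\lambda^4n$. By Lemma \ref{lem:clean}(ii), it suffices to find an aligned set of size at least $d/8$. We may therefore assume that $b\le d/4$. Define
\[
a=\frac1b\sum_{y\in B}u_y\qquad\text{and}\qquad w=\frac1b\sum_{y\in B}(u_y-a)\otimes(u_y-a).
\]
With $Q=I-J/b$, the Gram matrix of the vectors $u_y-a$ is $QM[B]Q=Q(M[B]-J)Q$. Hence
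\[
\|w\|^2=\frac{\|Q(M[B]-J)Q\|^2}{b^2}\le\frac{\|M[B]-J\|^2}{b^2}\le\frac{3\lambda^3+\lambda^2}b=O\Big(\frac{\lambda^4}d\Big).
\]
For $x\notin B$, let $p_x=\langle a,u_x\rangle$, which is the proportion of $B$ adjacent to $x$. Then
\[
\langle w,u_x\otimes u_x\rangle=\frac1b\sum_{y\in B}(A_{xy}-p_x)^2=p_x(1-p_x).
\]
Summing over $x\notin B$ and using the Cauchy--Schwarz inequality, we get
\[
\sum_{x\notin B}p_x(1-p_x)\le\|w\|\Big\|\sum_{x\notin B}u_x\otimes u_x\Big\|\le\|w\|\sqrt{dn+\lambda^2n}=O(\lambda^2\sqrt n)\le\frac d{8000}.
\]
The minimum degree condition gives $\sum_{x\notin B}p_x\ge d/2-b\ge d/4$. By the last display, the vertices with $p_x<0.999$ contribute at most $d/8$ to this sum. So the set $X=\{x\notin B:p_x\ge0.999\}$ has size at least $d/8$. Finally, $\|a\|^2\le1+\lambda/b\le1.001$, so the vector $a/1.001$ shows that $X$ is aligned.
\end{proof}

\section{Large cuts}\label{sec:cuts}

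For Theorem \ref{thm:Kr}, we need one more bound on the smallest eigenvalue, which is effective for very dense graphs. It is due to Nikiforov \cite{Nik}; we give a short proof with a weaker constant.

\begin{lemma}\label{lem:nik}
If $G$ is a $K_r$-free graph with $n$ vertices and average degree $d>0$, then $|\lambda_n|\ge n(d/(16n))^{r-1}$.
\end{lemma}

\begin{proof}
As before, we may assume that the minimum degree is at least $d/2$. Write $\lambda=|\lambda_n|$, $M=A+\lambda I$ and $q=d/(16n)$, and suppose that $\lambda<q^{r-1}n$. In particular, $\lambda\le d$. For every set $B$ of vertices, the Cauchy--Schwarz inequality gives
\[
(d|B|/2)^2\le(\one_B^TM\one)^2\le(\one_B^TM\one_B)(\one^TM\one)\le\big(2e(G[B])+\lambda|B|\big)\cdot2dn.
\]
So if $q|B|\ge\lambda$, then $G[B]$ has average degree at least $2q|B|-\lambda\ge q|B|$. Starting from the whole vertex set, we can therefore pass $r-1$ times to the neighbourhood of a vertex in the current set, keeping a $q$-fraction of the vertices each time. The chosen vertices and any vertex of the final set form a copy of $K_r$, a contradiction.
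\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:Kr}]
Delete the isolated vertices, so that $G$ has at most $2m$ vertices. Both theorems hold if $\surp(G)=\Omega(m/\log m)$. Otherwise, Lemma \ref{lem:reduction} gives an induced subgraph $G'$. Let $n$ be its number of vertices, $d$ its average degree, and $\lambda$ twice the absolute value of its smallest eigenvalue. As $G'$ has an edge, $\lambda\ge2$. We have
\begin{equation}\label{eq:reduced}
dn=\Omega\big(m/(\log m)^2\big)\qquad\text{and}\qquad\surp(G)\ge\lambda n/16.
\end{equation}
Put $\Lambda=C(\log 2m)^{68}$, where $C$ is the constant of Theorem \ref{thm:eigen}.

We first prove Theorem \ref{thm:main}. If $d^2<\Lambda\lambda^4n$, then, using $d\le n$,
\[
\lambda n\ge\Lambda^{-1/4}d^{1/2}n^{3/4}\ge\Lambda^{-1/4}(dn)^{5/8}.
\]
If $d^2\ge\Lambda\lambda^4n$, then also $d\ge\Lambda\lambda^4$, and Theorem \ref{thm:eigen}(ii) gives $\omega\ge d/(C\lambda^2)$. In this case
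\[
\lambda n\ge\frac{n\sqrt d}{\sqrt{C\omega}}\ge\frac{(dn)^{3/4}}{\sqrt{C\omega}}.
\]
As $\Lambda^{1/4}=O((\log m)^{17})$, the theorem follows from \eqref{eq:reduced} in both cases.

Now let $G$ be $K_r$-free. By Theorem \ref{thm:eigen}(i), we must have $d<r\Lambda\lambda^4$. This inequality and Lemma \ref{lem:nik} give, respectively,
\[
(\lambda n)^4\ge\frac{(dn)\,n^3}{r\Lambda}\qquad\text{and}\qquad\lambda n=\Omega_r\Big(\frac{(dn)^{r-1}}{n^{2r-4}}\Big).
\]
Raise the first bound to the power $2r-4$ and the second to the power $3$, and multiply. The result is $(\lambda n)^{8r-13}=\Omega_r\big(\Lambda^{-(2r-4)}(dn)^{5r-7}\big)$. Since $\frac{2r-4}{8r-13}\le\frac14$, we conclude that
\[
\lambda n=\Omega_r\Big(\Lambda^{-1/4}(dn)^{\frac{5r-7}{8r-13}}\Big).
\]
The exponent equals $\frac58+\frac9{8(8r-13)}$, so \eqref{eq:reduced} completes the proof of Theorem \ref{thm:Kr}.
\end{proof}

It remains to check sharpness, which is a standard computation in random graphs.

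\begin{lemma}\label{lem:random}
Let $n$ be sufficiently large, and let $k$ be an integer with $8\log n\le k\le n$. There is a $K_k$-free graph with $n$ vertices, $m\ge n^2/5$ edges and surplus $O\big(m^{3/4}\sqrt{(\log m)/k}\big)$.
\end{lemma}

\begin{proof}
Let $q=4(\log n)/k\le1/2$, and include each edge independently with probability $1-q$. With high probability, there are at least $n^2/5$ edges. The expected number of copies of $K_k$ is at most $(ne^{-q(k-1)/2})^k\le n^{-k/2}$. For fixed $v\in\{-1,1\}^n$, the variable $-v^TAv$ is a sum of independent terms bounded by $2$ in absolute value, with mean $(1-q)(n-(\sum_xv_x)^2)\le n$ and variance $O(qn^2)$. As $qn\ge1$, Bernstein's inequality shows that it is at most $O(n\sqrt{qn})$ with probability at least $1-4^{-n}$. A union bound over $v$ and \eqref{eq:surp} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:delta}]
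If $\omega\le m^{1/2-\delta}$, then $m^{3/4}/\sqrt\omega\ge m^{1/2+\delta/2}$, so the first statement follows from Theorem \ref{thm:main}. For the second, apply Lemma \ref{lem:random} with $k=\lfloor(n^2/5)^{1/2-\delta}\rfloor$. The resulting graph has no clique of size $m^{1/2-\delta}$, and its surplus is $O(m^{1/2+\delta/2}\sqrt{\log m})$.
\end{proof}

\end{document}
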